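# Interval Structures, Greedy Elimination, and Exactness of Garside and Affine Artin–Tits Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Garside group is exact, that is, has Yu's property A. The same holds for weak Garside groups and for countable quasi-Garside groups of finite height. The proof uses an elimination algorithm on the lattice of divisibility. Each step collapses the orbits of a greedy map and leaves a structure of the same kind whose interval of simples is shorter. It follows that all complex braid groups and all affine Artin–Tits groups are exact, and hence embed coarsely in a Hilbert space.

**Keywords.** Garside Structures, Interval Groups, Normal Forms, Artin–Tits Groups, Complex Braid Groups, Exactness, Property A.

## 1 Introduction

We recall what is needed about exact groups and Garside structures, and then state the results. All groups are countable and discrete.

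### 1.1 Exact groups

For a countable set $L$, let $\mathrm{Prob}(L)$ be the set of probability measures on $L$, with the $\ell^1$-norm $\|\cdot\|$.

**Definition 1.1.** An action of a group $G$ on a nonempty compact Hausdorff space $\Omega$ is *amenable* if there is a net of continuous maps $\mu_\alpha:\Omega\to \mathrm{Prob}(G)$ with $\sup_\xi\|g\mu_\alpha(\xi)-\mu_\alpha(g\xi)\|\to0$ for every $g\in G$. The group $G$ is *exact* if it admits such an action.

For a finitely generated group, exactness is equivalent to property A. It implies that the group embeds coarsely in a Hilbert space [Yu] and that the Baum–Connes assembly map with coefficients is injective [Hi]. Exactness passes to subgroups, finite-index overgroups, extensions and amalgamated products. We refer to Chapter 5 of [BO] for the general theory.

We use the following criterion of Ozawa (Proposition 11 of [Oz]; Proposition 5.2.1 of [BO]).

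**Theorem 1.2.** *Let $G$ act on a nonempty compact metrizable space $\Omega$ and on a countable set $L$. Suppose that for every finite $F\subset G$, every $\varepsilon>0$ and every Borel probability measure $m$ on $\Omega$, there is a Borel map $\nu:\Omega\to\mathrm{Prob}(L)$ such that*
$$\int_\Omega\|g\nu(\xi)-\nu(g\xi)\|\,dm(\xi)<\varepsilon\qquad\text{for all }g\in F.$$
*If the stabilizers of the points of $L$ are exact, then $G$ is exact. If they are amenable, then the action on $\Omega$ is amenable.*

The cited statements ask for one net of maps that works for all $m$. Such a net is obtained by applying the hypothesis above to averages of finitely many measures.

### 1.2 Garside groups and interval structures

**Definition 1.3.** A *quasi-Garside monoid* is a cancellative monoid $M$ with an element $\Delta$ such that:

1. each element is a product of only boundedly many nontrivial factors;
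2. left divisibility and right divisibility are lattice orders;
3. the left and right divisors of $\Delta$ coincide and generate $M$.

The divisors of $\Delta$ are the *simples*. The monoid is *Garside* if there are finitely many simples. Its *height* is the largest number of nontrivial factors in a factorization of $\Delta$. The same terms apply to the group of fractions.

Some authors weaken condition 1. We write "of finite height" to stress that we keep it.

A *weak Garside group* is a vertex group of the groupoid of fractions of a Garside category with finitely many simples [Be1, DDGKM].

Many examples come from intervals. Let $w$ be a balanced element of a group with a generating set, and suppose that the interval $[1,w]$ is a lattice for both divisions. By a theorem of Michel and its extension to infinite intervals, the interval monoid $M([1,w])$ is quasi-Garside (see Section 3.1 of [Ne] and Chapter VI of [DDGKM]). Its height is the length of $w$.

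### 1.3 Motivations and main results

Garside groups behave like nonpositively curved groups; for instance, they are Helly groups [HO]. Yet exactness has been known only under additional hypotheses.

Linear groups are exact [GHW], and this covers the spherical Artin–Tits groups [CW, Di]. Hierarchically hyperbolic groups are exact [BHS]. Guentner and Niblo treated the Artin–Tits groups of type FC [GN], and Blufstein, Chepoi, Gui and Osajda recently treated those of almost large type [BCGO]. To our knowledge, the problem was open for Garside groups in general and for the affine Artin–Tits groups of types $\tilde E_6,\tilde E_7,\tilde E_8,\tilde F_4$.

**Theorem A.** *Every Garside group, every weak Garside group, and every quasi-Garside group of finite height is exact.*

**Theorem B.** *Every complex braid group and every affine Artin–Tits group is exact.*

Both follow from Theorem 4.3, which concerns actions on semilattices and allows infinite stabilizers.

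The method has an analogue in Neaime's thesis [Ne], where interval Garside structures for $B(e,e,n)$ are built from geodesic normal forms in $G(e,e,n)$. Those normal forms come from an elimination. A greedy word brings one row of a monomial matrix to its standard position, the row is deleted, and a smaller matrix of the same kind remains.

We run an elimination of this sort on the interval structure itself, with the height in place of the size of the matrix. A general Garside group has no rows, so the order of elimination must be supplied as extra data, which we call a *schedule*. The schedules form a compact space, and we prove that the group acts amenably on it. None of the theorems of [Ne] is needed.

Other ingredients also have precedents. The viewpoint of lattices with a cofinal automorphism is used by Haettel and Huang [Ha, HH]. Averaging along merging rays is the classical argument for trees. Induction on the dimension at infinity appears in work of Caprace on Hadamard spaces [Ca] and of Lécureux on buildings [Le].

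Section 2 introduces schedules, and Section 3 describes the elimination. Section 4 proves exactness, and Section 5 gives the applications.

## 2 Schedules

In this section we isolate the properties of divisibility that survive the elimination, and we construct the compact space.

### 2.1 $\Delta$-semilattices

**Definition 2.1.** A *$\Delta$-semilattice of height at most $n$* is a nonempty poset $L$, in which any two elements have a join $x\vee y$, together with an order automorphism $\Delta$ such that:

- (a) $x\le\Delta x$ for all $x$;
- (b) for all $x,y$, there is $k\ge0$ with $y\le\Delta^kx$;
- (c) every chain $x=y_0<y_1<\dots<y_m=\Delta x$ has $m\le n$.

An *action* on $L$ is an action by order automorphisms that commute with $\Delta$.

If $\Delta x=x$ for some $x$, then $L=\{x\}$ by (b). So either $L$ is a point, or $x<\Delta x$ for all $x$. In particular, a $\Delta$-semilattice of height $0$ is a point.

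**Example 2.2.** Let $G$ be the group of fractions of a quasi-Garside monoid $M$ of height $n$. Put $x\le y$ if $x^{-1}y\in M$. This is a lattice order, right multiplication by $\Delta$ is an order automorphism, and every element lies below some power of $\Delta$ [DDGKM]. Thus $G$ is a $\Delta$-semilattice of height at most $n$, on which $G$ acts freely by left multiplication.

**Lemma 2.3.** *In a $\Delta$-semilattice, every nondecreasing sequence that is bounded above is eventually constant. Hence a nonempty subset that is closed under joins and bounded above has a greatest element.*

*Proof.* Let $y_0\le y_1\le\dots\le z$. We show by induction on $k$ that the sequence $(y_i\vee\Delta^{-k}z)_i$ is eventually constant. This is clear for $k=0$.

Suppose that $y_i\vee\Delta^{-k}z=v$ for all large $i$. For these $i$ we have
$$\Delta^{-1}v=\Delta^{-1}y_i\vee\Delta^{-k-1}z\ \le\ y_i\vee\Delta^{-k-1}z\ \le\ v .$$
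By (c), the middle term is eventually constant. This completes the induction.

For large $k$ we have $\Delta^{-k}z\le y_0$, which gives the first assertion. A subset as in the second assertion therefore has a maximal element. Since the subset is closed under joins, this element is the greatest. ∎

### 2.2 The space of schedules

Let $L$ be a $\Delta$-semilattice, and put $\Pi=\{(x,y)\in L^2 : x\not\le y\}$.

**Definition 2.4.** A *schedule* on $L$ is a surjection $T$ from $\Pi$ onto a totally ordered set $J$, extended by $T(x,y)=-\infty$ when $x\le y$, such that:

- (S1) $T(x,z)\le\max\big(T(x,y),T(y,z)\big)$;
- (S2) $T(x\vee x',y)\le\max\big(T(x,y),T(x',y)\big)$;
- (S3) for $(x,y)\in\Pi$, the element $T(\Delta x,\Delta y)$ is the immediate successor of $T(x,y)$ in $J$.

Two schedules are identified if they induce the same total preorder on $\Pi$.

The elements of $J$ are called *times*. One should read $T(x,y)$ as the time at which the inequality $x\le y$ becomes true. By (S3), every time $j$ has an immediate successor $j+1$ and an immediate predecessor $j-1$. The set $J$ may consist of many copies of $\mathbb Z$.

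**Example 2.5.** Fix $o\in L$. For $(x,y)\in\Pi$, put
$$T_o(x,y)=\min\{j\in\mathbb Z : x\le y\vee\Delta^jo\}.$$
The minimum exists by (b). Conditions (S1) and (S2) follow from the definition of a join, and $T_o(\Delta x,\Delta y)=T_o(x,y)+1$. So $T_o$ is a schedule.

Let $\Omega(L)$ be the set of schedules, viewed as a subset of $\{0,1\}^{\Pi\times\Pi}$ through the associated preorders $\preceq$.

**Proposition 2.6.** *If $L$ is countable, then $\Omega(L)$ is a nonempty compact metrizable space. Every group acting on $L$ acts on $\Omega(L)$ by homeomorphisms.*

*Proof.* The set is nonempty by Example 2.5. Each instance of totality, transitivity, (S1) or (S2) involves finitely many coordinates.

Condition (S3) says that, for all $p,q\in\Pi$, we have $\Delta p\not\preceq p$, and either $q\preceq p$ or $\Delta p\preceq q$. Each instance again involves finitely many coordinates. Hence $\Omega(L)$ is closed. A group acting on $L$ permutes the coordinates and preserves these conditions. ∎

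## 3 Greedy elimination

Let $L$ be a $\Delta$-semilattice of height at most $n$ that is not a point, and fix a schedule $T$ on it. We construct a canonical quotient of $L$ of smaller height.

### 3.1 The greedy map

For $j\in J$ and $x\in L$, put
$$D_j(x)=\{y\in L : T(y,x)\le j\}.$$
This set contains $x$ and increases with $j$. It is downward closed by (S1) and closed under joins by (S2). Conditions (S1) and (S3) also give
$$y\in D_j(x)\ \Longrightarrow\ D_j(y)\subset D_j(x),\qquad\qquad D_{j+1}(\Delta x)=\Delta D_j(x).\tag{3.1}$$

**Definition 3.1.** A time $j$ is *early* if $D_j(x)$ is bounded above for some $x$. The set of early times is denoted by $J_0$.

**Lemma 3.2.** *The set $J_0$ is an initial segment of $J$ that is stable under $j\mapsto j\pm1$. If $j\in J_0$, then every set $D_j(x)$ has a greatest element $\kappa_j(x)$, and*
$$T(y,x)\le j\iff\kappa_j(y)\le\kappa_j(x),\qquad\qquad\kappa_{j+1}(\Delta x)=\Delta\kappa_j(x).$$

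*Proof.* The first assertion follows from monotonicity in $j$ and from (3.1).

Suppose that $D_j(x)$ is bounded above, and let $y\in L$. Choose $k\ge0$ with $y\le\Delta^kx$. Then
$$D_j(y)\subset D_{j+k}(\Delta^kx)=\Delta^kD_j(x).$$
So $D_j(y)$ is bounded above, and it has a greatest element by Lemma 2.3. The two formulas follow from (3.1). ∎

The next lemma shows in particular that early times exist.

**Lemma 3.3.** *For every $x\in L$, the set $\{T(y,x): y\not\le x\}$ has a least element $e(x)$. This time is early.*

*Proof.* First consider the elements $y$ with $x<y\le\Delta x$. Let $m_j$ be the greatest element of $D_j(x)\cap[x,\Delta x]$, which exists by Lemma 2.3. The elements $m_j$ form a chain in $[x,\Delta x]$.

Suppose that $y,y'$ are two such elements with $j=T(y,x)<T(y',x)=j'$. Then $y'\le m_{j'}$ and $y'\not\le m_j$, so $m_j<m_{j'}$. By (c), the function $T(\cdot,x)$ takes finitely many values on these elements. Let $e(x)$ be the least of them.

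Now let $y\not\le x$ be arbitrary. By (a) and (b), there is a largest $k\ge0$ with $\Delta^{-k}y\not\le x$. Then $\Delta^{-k}y\le\Delta x$, so $y'=x\vee\Delta^{-k}y$ satisfies $x<y'\le\Delta x$. By (S2) and (S1),
$$e(x)\le T(y',x)\le T(\Delta^{-k}y,x)\le T(y,x).$$

Finally, $D_{e(x)-1}(x)=\{y: y\le x\}$ is bounded above. So $e(x)-1$ is early, and hence so is $e(x)$. ∎

**Definition 3.4.** The *greedy map* $f:L\to L$ is given by $f(x)=\kappa_{e(x)}(x)$. By construction, $x<f(x)$.

**Example 3.5.** Let $L$ be a Garside group with the schedule $T_1$, and let $x$ be positive and not divisible by $\Delta$. Then $e(x)=1$ and $f(x)=x\vee\Delta=x'\Delta$, where $x'$ is obtained from $x$ by deleting its greatest simple right divisor. So, up to $\Delta$, the map $f$ erases the last letter of the right greedy normal form.

**Lemma 3.6.** *Let $x\in L$, and put $x_k=f^k(x)$ and $e_k=e(x_k)$. The sequence $(e_k)$ is strictly increasing and has no upper bound in $J_0$. For $j\in J_0$, we have $\kappa_j(x)=x_k$, where $k$ is the least index with $e_k>j$.*

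*Proof.* By (3.1), we have $D_{e_k}(x_{k+1})=D_{e_k}(x_k)$, and the greatest element of this set is $x_{k+1}$. Hence $e_{k+1}>e_k$.

By (S1), we have $T(x_k,x)\le e_{k-1}$ for $k\ge1$. If some $j\in J_0$ bounded all the $e_k$, then the strictly increasing sequence $(x_k)$ would lie below $\kappa_j(x)$. This contradicts Lemma 2.3.

Let $j\in J_0$, and let $k$ be the least index with $e_k>j$. Then $T(x_k,x)\le j$ and $x\le x_k$, so $D_j(x)=D_j(x_k)$. Since $j<e(x_k)$, the greatest element of this set is $x_k$. ∎

### 3.2 The quotient structure

Write $x\lesssim y$ if $T(x,y)\in J_0\cup\{-\infty\}$. This is a preorder, by (S1) and because $J_0$ is an initial segment. Let $L'$ be the associated poset and $\pi:L\to L'$ the projection.

**Lemma 3.7.** *We have $\pi(x)=\pi(y)$ if and only if $f^k(x)=f^l(y)$ for some $k,l\ge0$.*

*Proof.* We have $\pi(\kappa_j(x))=\pi(x)$ for every early time $j$. In particular $\pi\circ f=\pi$, which gives one implication.

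Conversely, suppose that $\pi(x)=\pi(y)$. Choose $j\in J_0$ at least as large as $T(x,y)$ and $T(y,x)$. Then $\kappa_j(x)=\kappa_j(y)$ by Lemma 3.2. By Lemma 3.6, this element lies in the forward orbits of both $x$ and $y$. ∎

**Proposition 3.8.** *The poset $L'$ is a $\Delta$-semilattice of height at most $n-1$, and $T$ induces a schedule on it.*

*Proof.* By (S2), the element $\pi(x\vee y)$ is the join of $\pi(x)$ and $\pi(y)$. Since $J_0$ is stable under $j\mapsto j\pm1$, the map $\Delta$ induces an order automorphism of $L'$. Properties (a) and (b) pass to $L'$.

*The schedule.* Let $\overline T$ be obtained from $T$ by replacing every early value by $-\infty$. This replacement is monotone, so $\overline T$ satisfies (S1) and (S2). By (S1), the value $\overline T(x,y)$ depends only on $\pi(x)$ and $\pi(y)$. It equals $-\infty$ exactly when $\pi(x)\le\pi(y)$. Its other values form the final segment $J\setminus J_0$, in which (S3) still holds.

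*The height.* Since $L$ is not a point, we have $n\ge1$. Consider a chain
$$\pi(x)=\pi(y_0)<\pi(y_1)<\dots<\pi(y_m)=\pi(\Delta x),\qquad m\ge1,$$
where we take $y_0=x$ and $y_m=\Delta x$. Use the notation of Lemma 3.6 for $x$. By that lemma, we can choose $k$ so large that $j=e_k$ satisfies $T(y_i,y_{i+1})\le j$ for all $i$.

By Lemma 3.2, we have $\kappa_j(y_i)\le\kappa_j(y_{i+1})$. These inequalities are strict, because the images in $L'$ are distinct. Lemmas 3.2 and 3.6 identify the two ends of the chain:
$$\kappa_j(y_0)=x_{k+1},\qquad\qquad \kappa_j(y_m)=\Delta\kappa_{j-1}(x)=\Delta x_k .$$
Since $x_k<x_{k+1}$, we obtain the following chain in $L$:
$$x_{k+1}=\kappa_j(y_0)<\dots<\kappa_j(y_m)=\Delta x_k<\Delta x_{k+1}.$$
Hence $m+1\le n$ by (c). ∎

### 3.3 The algorithm

We now repeat the construction.

> **Algorithm 1.**
>
> **Input:** a $\Delta$-semilattice $L_0=L$ of height at most $n$, with a schedule.
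>
> **For** $i$ **from** $0$ **to** $n-1$:
>
> - if $L_i$ is a point, put $f_i=\mathrm{id}$ and $L_{i+1}=L_i$;
> - otherwise, let $f_i$ be the greedy map of $L_i$, and put $L_{i+1}=L_i'$ with the induced schedule.
>
> **Output:** the surjections $L_0\to L_1\to\dots\to L_n$ and the maps $f_i:L_i\to L_i$.

**Example 3.9.** Let $L=\mathbb Z^n$ with the product order, and let $\Delta$ add $(1,\dots,1)$. Order $J=\{1,\dots,n\}\times\mathbb Z$ lexicographically, and put
$$T(x,y)=\max\{(i,x_i): x_i>y_i\}.$$
This schedule is the limit of the schedules $T_o$ for $o=(-N,-2N,\dots,-nN)$, as $N\to\infty$.

The early times are the pairs $(1,a)$. The greedy map adds $1$ to the first coordinate, and $L'=\mathbb Z^{n-1}$. So each step deletes one coordinate, just as each step of the algorithm of [Ne] deletes one row.

Lemma 3.7 and Proposition 3.8 give the following summary. Its last assertion holds because the algorithm makes no choices.

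**Proposition 3.10.** *The set $L_n$ is a point. Two elements of $L_i$ have the same image in $L_{i+1}$ if and only if their forward orbits under $f_i$ meet.*

*Write $L_i^\xi$ and $f_i^\xi$ for the output attached to $\xi\in\Omega(L)$. If $G$ acts on $L$, then each $g\in G$ induces bijections $L_i^\xi\to L_i^{g\xi}$ that commute with the surjections and with the maps $f_i$.*

## 4 Exactness

In this section, $L$ is a countable $\Delta$-semilattice of height at most $n$, with $n\ge1$, on which a group $G$ acts. We construct almost equivariant measures by running Algorithm 1 backwards.

For $\xi\in\Omega(L)$, $a\in L_i^\xi$ and $N\ge1$, put
$$A_N(a)=\frac1N\sum_{k=0}^{N-1}\delta_{(f_i^\xi)^k(a)}\in\mathrm{Prob}(L_i^\xi).$$
We have $\|A_N(a)-A_N(f_i^\xi(a))\|\le2/N$. So Proposition 3.10 gives
$$\lim_{N\to\infty}\|A_N(a)-A_N(a')\|=0\quad\text{if $a,a'$ have the same image in }L^\xi_{i+1}.\tag{4.1}$$

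Fix an enumeration of $L$, and regard the elements of each $L_i^\xi$ as subsets of $L$. For $c\in L_{i+1}^\xi$, let $s_i^\xi(c)\in L_i^\xi$ be the class of the first element of $c$. Thus $s_i^\xi$ is a section of $L_i^\xi\to L_{i+1}^\xi$.

Given positive integers $N_0,\dots,N_{n-1}$, define $\nu_i^\xi\in\mathrm{Prob}(L_i^\xi)$ by descending induction. Let $\nu_n^\xi$ be the point mass, and put
$$\nu_i^\xi=\sum_{c\in L_{i+1}^\xi}\nu_{i+1}^\xi(c)\,A_{N_i}\big(s_i^\xi(c)\big).$$
The measure $\nu_i^\xi$ involves only $N_i,\dots,N_{n-1}$.

The sections need not be equivariant. For $g\in G$, we measure the resulting error by
$$R_i(g,\xi)=\sum_{c\in L_{i+1}^\xi}\nu_{i+1}^\xi(c)\,\Big\|A_{N_i}\big(g\,s_i^\xi(c)\big)-A_{N_i}\big(s_i^{g\xi}(gc)\big)\Big\|.$$

**Lemma 4.1.** *The maps $\xi\mapsto\nu_0^\xi$ and $\xi\mapsto R_i(g,\xi)$ are Borel.*

*Proof.* Write $[x]_i$ for the class of $x$ in $L_i^\xi$. We claim that, for all $x,y\in L$, the conditions
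$$[x]_i\le[y]_i\qquad\text{and}\qquad f_i^\xi([x]_i)=[y]_i$$
define Borel sets of schedules $\xi$.

The first condition does not depend on $\xi$ when $i=0$. Suppose that it is Borel for some $i$. The times of $L_i^\xi$ are represented by the pairs $p=(u,v)$ with $[u]_i\not\le[v]_i$, and they are compared by $\preceq_\xi$. For such a pair, the condition $[y]_i\in D_{T(p)}([x]_i)$ means that $[y]_i\le[x]_i$ or $(y,x)\preceq_\xi p$. It is therefore Borel.

The conditions "$L_i^\xi$ is a point", "$T(p)$ is early", "$T(p)=e([x]_i)$" and "$[y]_i=\kappa_{T(p)}([x]_i)$" are built from the preceding ones by Boolean operations and quantifiers over the countable set $L$. So they are Borel as well. The same then holds for $f_i^\xi([x]_i)=[y]_i$ and for $[x]_{i+1}\le[y]_{i+1}$. This proves the claim.

It follows that "$x$ is the first element of $[x]_i$" is a Borel condition. Index each sum over classes by their first elements. Then $\nu_i^\xi([x]_i)$ and $R_i(g,\xi)$ are obtained from Borel functions by arithmetic operations, absolute values and countable sums. ∎

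**Proposition 4.2.** *Let $F\subset G$ be finite, let $\varepsilon>0$, and let $m$ be a Borel probability measure on $\Omega(L)$. The integers $N_i$ can be chosen so that*
$$\int\|g\nu_0^\xi-\nu_0^{g\xi}\|\,dm(\xi)<\varepsilon\qquad\text{for all }g\in F.$$

*Proof.* By Proposition 3.10, we have $gA_N(a)=A_N(ga)$. With $c$ running over $L_{i+1}^\xi$, this gives
$$g\nu_i^\xi=\sum_c\nu_{i+1}^\xi(c)\,A_{N_i}\big(g\,s_i^\xi(c)\big),\qquad\qquad \nu_i^{g\xi}=\sum_c\nu_{i+1}^{g\xi}(gc)\,A_{N_i}\big(s_i^{g\xi}(gc)\big).$$
Therefore
$$\|g\nu_i^\xi-\nu_i^{g\xi}\|\le R_i(g,\xi)+\|g\nu_{i+1}^\xi-\nu_{i+1}^{g\xi}\|.$$
Since $L_n^\xi$ and $L_n^{g\xi}$ are points, we obtain
$$\|g\nu_0^\xi-\nu_0^{g\xi}\|\le\sum_{i=0}^{n-1}R_i(g,\xi).\tag{4.2}$$

We choose the integers in the order $N_{n-1},N_{n-2},\dots,N_0$. Suppose that $N_{n-1},\dots,N_{i+1}$ have been chosen, so that $\nu_{i+1}^\xi$ is fixed.

The elements $g\,s_i^\xi(c)$ and $s_i^{g\xi}(gc)$ both project to $gc$. By (4.1), each norm in the definition of $R_i(g,\xi)$ tends to $0$ as $N_i\to\infty$. These norms are at most $2$. Dominated convergence, applied first to the sum over $c$ and then to the integral, shows that $\int R_i(g,\xi)\,dm(\xi)\to0$.

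Choose $N_i$ so that this integral is less than $\varepsilon/n$ for all $g\in F$. Later choices do not affect $R_i$. Integrating (4.2) proves the proposition. ∎

Proposition 2.6, Lemma 4.1 and Proposition 4.2 verify the hypotheses of Theorem 1.2. We have proved the following.

**Theorem 4.3.** *Let $G$ act on a countable $\Delta$-semilattice $L$ of finite height. If the stabilizers of the points of $L$ are exact, then $G$ is exact. If they are amenable, then the action of $G$ on $\Omega(L)$ is amenable.*

**Remark 4.4.** The intervals $[x,\Delta x]$ may be infinite, but the bound (c) cannot be dropped. Indeed, let $G$ be any finitely generated group with a word metric $d$. Consider the functions
$$z\mapsto\max_{1\le i\le r}\big(d(x_i,z)+a_i\big),\qquad x_i\in G,\ a_i\in\mathbb Z,$$
ordered pointwise, and let $\Delta$ add $1$. They form a countable semilattice satisfying (a) and (b). Each function attains its minimum on a finite set, so $G$ acts with finite stabilizers. However, some finitely generated groups are not exact (see [Os]).

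## 5 Applications

We now apply Theorem 4.3 to the groups of the introduction.

### 5.1 Garside groups

*Proof of Theorem A.* A quasi-Garside group of finite height acts freely on the $\Delta$-semilattice of Example 2.2, so Theorem 4.3 applies.

Let $G$ be a weak Garside group, given as the vertex group of a Garside groupoid at an object $v$. Let $L$ be the set of morphisms of the groupoid with source $v$, ordered by left divisibility. Let $\Delta$ act by composition on the right with the Garside morphism at the target.

As in the one-object case, $L$ is a lattice, and $\Delta$ is an order automorphism satisfying (a) and (b) [Be1, DDGKM]. Since there are finitely many simples, $L$ is countable and satisfies (c). The group $G$ acts freely on $L$ by composition on the left, so Theorem 4.3 applies again. ∎

**Corollary 5.1.** *The group attached to a countable balanced interval that is a lattice for both divisions is exact. So is the fundamental group of the complement of a complexified finite simplicial arrangement.*

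*Proof.* The first group is quasi-Garside of finite height. The second is weak Garside, by the work of Deligne [De] (see [Be1]). ∎

### 5.2 Complex braid groups and Artin–Tits groups

*Proof of Theorem B.* Exactness passes to direct products, so we may assume that the reflection group is irreducible.

The braid group of a well-generated complex reflection group is a Garside group [Be2]. For $d>1$, the group $B(de,e,n)$ embeds in the Artin–Tits group of type $B_n$ [BMR]. The braid group of $G_{31}$ embeds in the Artin–Tits group of type $E_8$ [Be2]. All these groups are exact by Theorem A. The remaining complex reflection groups have rank two. Their pure braid groups are products of a free group with $\mathbb Z$, and so they are exact too.

Now let $A$ be an irreducible affine Artin–Tits group. By Theorems A, B and C of McCammond and Sulway [MS], the group $A$ embeds in the interval group of a balanced lattice $[1,w]$ in a crystallographic group.

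This interval group is countable. The generators carry positive weights that are bounded away from zero, and the total weight is the same for all factorizations of $w$ in the interval. So the interval group is quasi-Garside of finite height. It is exact by Theorem A, and hence so is $A$. ∎

Following [HH], we say that a Coxeter diagram is of *cyclic type* if it is a cycle all of whose proper subdiagrams are spherical.

**Corollary 5.2.** *Let $A_S$ be an Artin–Tits group with $S$ finite. Suppose that every connected induced subdiagram without a label $\infty$ is spherical, affine, of cyclic type, or has three vertices. Then $A_S$ is exact.*

*Proof.* Spherical groups are Garside, and affine groups are exact by Theorem B. If $A$ is of cyclic type, then $A\times\mathbb Z$ is a Garside group [HH]. If $A$ has rank three, then it is isomorphic to its dual group, which is the interval group of a lattice of height three [DPS]. By Theorem A, the corollary therefore holds when no label is $\infty$.

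If $m_{st}=\infty$, then $A_S$ is the amalgamated product of $A_{S\setminus\{s\}}$ and $A_{S\setminus\{t\}}$ over $A_{S\setminus\{s,t\}}$, since standard parabolic subgroups embed [vdL]. We conclude by induction on $|S|$. ∎

The proof gives no control on the integers $N_i$, so it does not bound the asymptotic dimension. Example 3.9 suggests that each step of the elimination accounts for one dimension, which leads to the following question.

**Question 5.3.** Does every Garside group have finite asymptotic dimension, bounded in terms of its height?
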